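\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Samp}{\operatorname{Samp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\hmin}{H_{\min}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\T}{\mathsf T}
\newcommand{\M}{\mathsf M}
\newcommand{\MI}{\mathsf I}
\newcommand{\vv}{\mathbf v}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Quantum-Proof Extractors and Matrix Condensers:\\ Optimal Entropy Loss from an Almost-Logarithmic Seed}
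\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct explicit strong quantum-proof extractors with optimal entropy loss and almost-logarithmic seed length. For every source length $n$, conditional min-entropy $k$ and error $\eta$, the extractor has
\[
 \text{output length }k-2\log(1/\eta)-O(1)\quad\text{and seed length }O\Bigl(\log n+\log k\cdot\log\frac{\log k}{\eta}\Bigr).
\]
At constant error the seed has $O(\log n\log\log n)$ bits. The previous bound, due to De, Portmann, Vidick, and Renner (SIAM J.\ Comput., 2012), was $O(\log^3n)$. With an $O(\log n)$-bit seed we extract all but an $n^{-1/\log\log n}$ fraction of the entropy, up to an additive constant, for every $k$. Cheng and Wu (2026) extract a constant fraction when $k=\Omega(n)$.

The main ingredient is a quantum-proof condenser with a seed of constant length, built from monotone expanders. We also obtain strong matrix samplers whose randomness matches the known lower bound in its leading constant.
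\end{abstract}

\section{Introduction}
Privacy amplification turns a partly secret string into a shorter string that is almost perfectly secret. It consumes a public random seed, and it wastes some of the entropy of the original string. The central problem in constructing extractors is to make both costs small at once.

\paragraph{Seed length and entropy loss.}
A strong extractor~\cite{NZ96} maps an $n$-bit source of min-entropy $k$ and a $d$-bit seed to $m$ bits that are $\eta$-close to uniform given the seed. Its entropy loss is $k-m$. Radhakrishnan and Ta-Shma~\cite{RT00} showed that nontrivial extraction needs $d\geq\log(n-k)+2\log(1/\eta)-O(1)$ and loss at least $2\log(1/\eta)-O(1)$. Explicit constructions trade one cost against the other. Guruswami, Umans, and Vadhan~\cite{GUV09} extract any constant fraction of the entropy with seed length $O(\log(n/\eta))$, and reach optimal loss with seed length $\log n+O(\log k\cdot\log(k/\eta))$. At constant error, a logarithmic seed suffices for loss $k/\log^cn$~\cite{DKSS13,TU12}.

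\paragraph{Extraction against quantum side information.}
In quantum cryptography the adversary holds a quantum register $E$ correlated with the source $X$. The relevant entropy $\hmin(X\mid E)$ is minus the logarithm of the best probability of guessing $X$ from $E$~\cite{KRS09}. Let $\tau_j$ denote the uniform state on $j$ bits.

\begin{definition}[Quantum-proof extractors~\cite{DPVR12}]
A map $\Ext:\bits^n\times\bits^d\to\bits^m$ is a \emph{strong quantum-proof $(k,\eta)$ extractor} if
\[
 \tfrac12\norm{\rho_{\Ext(X,Y)YE}-\tau_m\otimes\tau_d\otimes\rho_E}_1\leq\eta
\]
whenever $\rho_{XE}$ is a classical--quantum (cq) state with $\hmin(X\mid E)\geq k$ and $Y$ is an independent uniform seed.
\end{definition}

A classical extractor need not be quantum-proof~\cite{GKKRW08}, and fewer constructions are known in this setting. Hashing has small loss but needs a seed at least as long as its output~\cite{Ren05,TSSR11}. De, Portmann, Vidick, and Renner~\cite{DPVR12} proved that Trevisan's extractor is quantum-proof. They obtain loss $4\log(1/\eta)+O(1)$ with seed length $O(\log^2(n/\eta)\log k)$. Ben-Aroya and Ta-Shma~\cite{BT12} obtained linear output from a logarithmic seed at entropy rates above one half. Cheng and Wu~\cite{CW26} recently extended this to every constant rate. Both of these constructions lose a constant fraction of the entropy. This leaves the following question:
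\begin{quote}
\emph{Can an almost-logarithmic seed extract all of the entropy against a quantum adversary?}
\end{quote}

\paragraph{Condensers.}
The best classical extractors first apply a condenser, which shortens the source while keeping its entropy. The analyses of these condensers use the polynomial method~\cite{GUV09,DKSS13} or, for seeds of constant length, sum--product and incidence theorems~\cite{BKSSW10,Raz05,Zuc07}. Such arguments concern sets of strings and do not apply to states of $E$. A general transfer theorem for condensers was announced in~\cite{CCVW16} and later withdrawn. So there is a second question:
\begin{quote}
\emph{Can a source be condensed with a very short seed in the presence of quantum side information?}
\end{quote}

\subsection{Our Results}
\paragraph{Optimal entropy loss.} Our main theorem answers the first question for all entropies and errors.

\begin{theorem}[Optimal entropy loss]\label{thm:main}
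For every $n\geq1$, $0\leq k\leq n$ and $0<\eta\leq1/2$, there is an explicit strong quantum-proof $(k,\eta)$ extractor $\Ext:\bits^n\times\bits^d\to\bits^m$ with
\[
 d=O\Bigl(\log n+\log k\cdot\log\frac{\log k}{\eta}\Bigr),\qquad m\geq k-2\log(1/\eta)-O(1).
\]
\end{theorem}

At constant error the seed length is within a factor $O(\log\log n)$ of $\log n$, and it is $O(\log n)$ whenever $k\leq n^{1/\log\log n}$. It is also shorter than the seed of the classical extractor of~\cite{GUV09} with the same loss. We do not reach seed length $O(\log(n/\eta))$ together with optimal loss for all $k$. That problem is open even without side information.

\paragraph{Seed length versus entropy loss.} Theorem~\ref{thm:main} is the case $\Delta=1$ of a tradeoff.

\begin{theorem}\label{thm:tradeoff}
Let $n,k,\eta$ be as above, let $\Delta\geq1$, and put $L=\max\{1,\log(k/\Delta)\}$. There is an explicit strong quantum-proof $(k,\eta)$ extractor with
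\[
 d=O\bigl(\log n+L\log(L/\eta)\bigr),\qquad m\geq k-\Delta-2\log(1/\eta)-O(1).
\]
\end{theorem}

For $\eta\geq1/\log^cn$, the choice $L=\log n/\log\log n$ gives $d=O(\log n)$ and $\Delta=k/n^{1/\log\log n}$. Table~\ref{tab:ext} compares these parameters with earlier work.

\begin{table}[htb]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Entropy & Seed length $d$ & Entropy loss $k-m$\\
\midrule
\multicolumn{4}{@{}l}{\emph{Classical sources}}\\
\cite{GUV09} & Any $k$ & $O(\log n)$ & $\theta k$\\
\cite{DKSS13,TU12} & Any $k$ & $O(\log n)$ & $k/\log^cn$\\
\cite{GUV09} & Any $k$ & $\log n+O(\log^2k)$ & $O(1)$\\
\midrule
\multicolumn{4}{@{}l}{\emph{Quantum side information}}\\
\cite{TSSR11} & Any $k$ & $O(k+\log n)$ & $O(1)$\\
\cite{DPVR12} & Any $k$ & $O(\log^2n\log k)$ & $O(1)$\\
\cite{CW26} & $k=\Omega(n)$ & $O(\log n)$ & $\theta k$\\
Theorem~\ref{thm:tradeoff} & Any $k$ & $O(\log n)$ & $k/n^{1/\log\log n}$\\
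Theorem~\ref{thm:main} & Any $k$ & $O(\log n+\log k\log\log k)$ & $O(1)$\\
\bottomrule
\end{tabular}
\caption{Explicit extractors at constant error. Here $\theta,c>0$ are arbitrary constants, and losses are stated up to an additive constant.}
\label{tab:ext}
\end{table}

\paragraph{Condensers with a constant seed.} The next theorem answers the second question.

\begin{theorem}\label{thm:qcond}
Fix $0<\mu,\delta<1$. For all sufficiently large $n$ and every integer $\mu n\leq k\leq n$, there is an explicit map $C:\bits^n\times\bits^d\to\bits^k$ with $d=O_{\mu,\delta}(1)$, linear for each seed, with the following property. If $\hmin(X\mid E)\geq k$ and $Z=C(X,Y)$ for an independent uniform seed $Y$, then $\rho_{ZYE}$ is within trace distance $\delta$ of a cq state with $\hmin(Z\mid YE)\geq(1-\delta)k$.
\end{theorem}

\paragraph{Strong matrix samplers.} A map $\Samp:\bits^r\times[t]\to\bits^m$ is a strong $D$-dimensional $(\delta,\varepsilon)$ matrix sampler~\cite{XZ25,CW26} if, for all functions $f_1,\ldots,f_t$ from $\bits^m$ to $D\times D$ contractions, the average of $f_i(\Samp(x,i))-\E f_i$ over $i$ has operator norm at most $\varepsilon$ for all but a $\delta$ fraction of $x$. Put $\Lambda=\log(2D/\delta)$. Cheng and Wu prove $r\geq m+\Lambda-2$, and achieve $r=m+O(\Lambda)$ with nearly optimal $t$. With more samples, we match the leading constant of their lower bound.

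\begin{theorem}\label{thm:sampler}
Let $m,D\geq1$, $0<\delta,\varepsilon\leq1/2$, $\Delta\geq1$ and $L=\max\{1,\log(\Lambda/\Delta)\}$. There is an explicit strong $D$-dimensional $(\delta,\varepsilon)$ matrix sampler with
\[
 r=m+\Lambda+\Delta+O(\log(\Lambda/\varepsilon)),\qquad t=\Lambda^{O(1)}(L/\varepsilon)^{O(L)}.
\]
In particular, for constant $\varepsilon$ one can take $r=m+(1+o(1))\Lambda$ and $t=\Lambda^{O(1)}$.
\end{theorem}

\subsection{Technical Overview}
\paragraph{Repairing a $k$-bit string.}
The usual route to optimal loss repeats an extractor $\log k$ times~\cite{WZ99} and pays $\log n$ seed bits each time. We instead keep one $k$-bit string $A$ and repair it in rounds. If $A$ lacks $u$ bits of entropy, then the source has $u$ bits of entropy given $A$. In each round we condense some of this entropy into a short string $B$ of high rate. We then move $A$ along the edge labelled $B$ in an expander, as in~\cite{GW97,RVW00}.

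Condensing the whole source in every round would again cost $\log n$ bits. So we keep $O(\log n)$ buffers of geometrically increasing lengths. In each round every buffer passes a condensed copy of itself to the next smaller one, and the smallest buffer supplies $B$. All buffers share one fresh seed of constant length. A round fails with constant probability, but later rounds correct the failure. The arrangement is inspired by the sorting network of Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS83} and by repeated condensing~\cite{LRVW03}.

\paragraph{Halving the length.}
The rounds need a constant-seed condenser that works at every entropy scale. The basic step maps a string $W=(A,B)$ to half its length and keeps more than half of its von Neumann entropy given $E$. Split $A$ and $B$ into symbols of constant size. The output is $A$, or $B$, or a symbolwise hash of $W$, or a string of sums $A_i+B_{\pi(i)}$, where $\pi$ is a matching from a monotone expander. Dvir and Shpilka~\cite{DS11} used monotone expanders to track the leading coordinates of a subspace. Here the chain rule plays the role of leading coordinates.

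The average entropies of the symbols are not enough for the analysis, because the positions that carry entropy may depend on $E$. Classically one would fix the value of $E$. We instead attach to each symbol a \emph{vector}, formed from the optimal measurements for predicting it. If no sum gains entropy, then matched symbols have nearby vectors, and expansion forces all vectors to be close to their mean. The operator layer cake formula~\cite{CL25,LHC25} shows that the mean is short. Short vectors imply that symbolwise hashing gains entropy.

\paragraph{From von Neumann entropy to min-entropy.}
We measure progress by the eigenvalue tails of sums of positive matrices. Randomized rounding and a concentration argument turn the halving step into a nearly lossless condenser for these tails. The rounds then obey a linear recurrence, which we solve by induction. A final lemma converts tail bounds into conditional min-entropy.

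\section{Preliminaries}
Logarithms have base two. In parameter bounds, $\log x$ stands for $\log\max\{2,x\}$. Hilbert spaces are finite-dimensional, and no constant depends on their dimension. A map is \emph{explicit} if it is computable in time polynomial in the lengths of its input and output. We write $C_y=C(\cdot,y)$, and $a=n-k$ for the entropy deficiency. Short inputs are padded with zeroes. For Hermitian $S$, the symbol $\{S>\lambda\}$ denotes a spectral projection, and $S_+$ is the positive part of $S$.

\subsection{Quantum side information and extraction}
Write a cq state as $\sum_x|x\rangle\langle x|\otimes\rho_x$. Then $\hmin(X\mid E)\geq k$ if and only if some density matrix $\omega$ satisfies $\rho_x\preceq2^{-k}\omega$ for all $x$~\cite{KRS09}. Revealing $j$ classical bits lowers $\hmin$ by at most $j$~\cite{Ren05}. For $\sigma\succeq0$, a projection $Q$, and projections $Q_1,\ldots,Q_M$ with sum $I$, the gentle measurement and pinching inequalities are
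\begin{equation}\label{eq:gentle}
 \norm{\sigma-Q\sigma Q}_1\leq2\sqrt{\Tr\sigma\cdot\Tr\sigma(I-Q)},\qquad \sigma\preceq M\sum_jQ_j\sigma Q_j.
\end{equation}
We use two known extractors, both only in Section~\ref{sec:extract}.

\begin{theorem}[{\cite[Theorem~1.7]{CW26}}]\label{thm:cw}
For all $n$, $0\leq a\leq n$ and $0<\eta\leq1/2$, there is an explicit strong quantum-proof $(n-a,\eta)$ extractor with $d=O(\log a+\log(1/\eta))$ and $m\geq n-O(a+\log(1/\eta))$.
\end{theorem}

\begin{lemma}[{\cite{Ren05,TSSR11}; see \cite[Lemma~4.1]{CW26}}]\label{lem:lhl}
Suppose a seeded map has collision probability at most $\xi$ on every pair of distinct inputs. Following it by an independent two-universal hash to $m$ bits gives a strong quantum-proof $(k,\frac12\sqrt{2^m(2^{-k}+\xi)})$ extractor for every $k$.
\end{lemma}

\subsection{Ensembles and matrix condensers}
An \emph{ensemble} is a finite family $\rho=(\rho_x)_x$ of positive semidefinite matrices on a common space. For a function $f$ of $x$, put
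\[
 \rho_{f=z}=\sum_{x:f(x)=z}\rho_x,\qquad \rho_E=\sum_x\rho_x,\qquad |\rho|=\Tr\rho_E,\qquad N(\rho)=|\rho|+\sum_x\rank\rho_x.
\]
The identity function is denoted by $X$. Let $S(f)=\sum_z\Tr(\rho_{f=z}\log\rho_{f=z})$ and $H(f\mid p)=S(p)-S(f,p)$, and omit $p$ when it is constant. Thus $H(f\mid p)$ is $|\rho|$ times the von Neumann entropy of $f$ given $p$ and $E$. It obeys the chain rule, it does not increase under further conditioning, and it lies in $[0,b|\rho|]$ if $f$ has $b$ bits. Put $\MI(f:f')=H(f)-H(f\mid f')$.

The \emph{tail} of $f$ at a real threshold $t$, and the \emph{mean loss} of $f$, are
\[
 \T_\rho(f,t)=\sum_z\Tr(\rho_{f=z}-2^tI)_+,\qquad \M_\rho(f)=\int_0^\infty\T_\rho(f,t)\,dt.
\]
The tail is nonincreasing in $t$ and at most $|\rho|$. It is convex in $\rho$, and $|\T_\rho-\T_{\rho'}|\leq\sum_x\norm{\rho_x-\rho'_x}_1$. With $\log_+\lambda=\max\{0,\log\lambda\}$, integrating over each eigenvalue gives
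\begin{equation}\label{eq:meanloss}
 0\leq\sum_z\Tr(\rho_{f=z}\log_+\rho_{f=z})-\M_\rho(f)\leq2|\rho|.
\end{equation}

\begin{definition}[Matrix condensers]
An ensemble is \emph{$g$-bounded} if $\rho_x\preceq I$ for all $x$ and $\rho_E\preceq2^gI$. A seeded map $C$ is a \emph{$(g,u,\eta)$ matrix condenser} if $\E_y\T_\rho(C_y,u)\leq\eta|\rho|$ for every $g$-bounded ensemble $\rho$.
\end{definition}

For the indicator function of a set of size $2^g$, this says that most elements lie in fibres of size $O(2^u)$, so about $u$ bits of entropy are lost. A $(g,u,\eta)$ matrix condenser is also a $(g',u+(g'-g)_+,\eta)$ matrix condenser for every $g'$, as one sees by rescaling $\rho$. Appendix~\ref{app:tails} proves the following two lemmas.

\begin{lemma}[Tails]\label{lem:tails}
Let $\rho$ be an ensemble and $f$ a function.
\begin{enumerate}
\item $\sum_z\Tr(\rho_{f=z}\{\rho_{f=z}>2^{t+1}\})\leq2\T_\rho(f,t)$.
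\item If $f$ determines $f'$, then $\T_\rho(f,t)\leq\T_\rho(f',t)$.
\item For each $z$, let $Q^1_z,\ldots,Q^M_z$ be projections with sum $I$, and put $\rho^j_x=Q^j_{f(x)}\rho_xQ^j_{f(x)}$. Then $\T_{\rho^j}(f,t)\leq\T_\rho(f,t)$ and $\T_\rho(f,t+\log M)\leq\sum_j\T_{\rho^j}(f,t)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Conditional condensing]\label{lem:conditional}
Let $C$ be a $(g,u,\eta)$ matrix condenser with $g,u\geq0$. Let $p,w$ be functions, where $w$ takes values in the domain of $C$. For every ensemble and every $t$,
\[
 \E_y\T\bigl((p,C_y(w)),t+u+3\bigr)\leq2\bigl[\T((p,w),t)+\T(p,t+g)+\eta\,\T(p,t)\bigr].
\]
\end{lemma}

\subsection{Expanders and the operator logarithm}
\begin{theorem}[Monotone expanders; Bourgain--Yehudayoff~\cite{BY13}]\label{thm:by}
There is a constant $c_0>0$ such that, for all sufficiently large $\ell$, there is an explicit family $\Psi$ of $O(1)$ strictly increasing partial maps from $[\ell]$ to $[\ell]$ with $|\bigcup_{\pi\in\Psi}\pi(U)|\geq(1+c_0)|U|$ whenever $|U|\leq\ell/2$.
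\end{theorem}

We add the identity map to $\Psi$. The graph with edges $\{i,\pi(i)\}$ has bounded degree and constant expansion. By Cheeger's inequality, any vectors $\mathbf b_1,\ldots,\mathbf b_\ell$ in a Hilbert space, with mean $\bar{\mathbf b}$, satisfy
\begin{equation}\label{eq:poincare}
 \sum_i\norm{\mathbf b_i-\bar{\mathbf b}}^2\leq O(1)\sum_{\pi\in\Psi}\sum_{i\in\operatorname{dom}\pi}\norm{\mathbf b_i-\mathbf b_{\pi(i)}}^2.
\end{equation}

Powers of the Margulis--Gabber--Galil graph give the following ordinary expanders.

\begin{theorem}[\cite{GG81}]\label{thm:gg}
There is an integer constant $d_0\geq2$ such that, for every even $k$ and every integer $\zeta\geq1$, there are explicit permutations $\Gamma_e$ of $\bits^k$, indexed by $e\in\bits^{d_0\zeta}$, whose average permutation matrix has norm at most $2^{-4\zeta}$ on vectors of mean zero.
\end{theorem}

The last tool is a form of the operator layer cake theorem of Cheng and Liu~\cite{CL25}, which is closely related to Frenkel's integral formula~\cite{Fre23}.

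\begin{theorem}[{\cite[Section~4]{LHC25}}]\label{thm:cake}
If $0\prec\sigma\preceq\omega$, then $\log\omega-\log\sigma=\int_0^\infty\{\omega-2^u\sigma>0\}\,du$.
\end{theorem}

\section{Halving the Length with a Constant Seed}\label{sec:halving}
A \emph{constant-seed linear map} is an explicit seeded map that is $\F_2$-linear for each seed and whose seed length does not depend on the input length.

\begin{theorem}[Halving]\label{thm:halving}
For every $0<\delta<1$ there are constants $0<c<1/2$ and $K$ with the following property. For all sufficiently large $n$, there is a constant-seed linear map $C$ from $n$ bits to $\lfloor n/2\rfloor$ bits such that every ensemble with $\rho_E\preceq2^{(1-\delta)n}I$ satisfies
\[
 \E_yH(C_y)\geq(\tfrac12+c)H(X)-KN(\rho).
\]
\end{theorem}

\subsection{Prediction vectors}
Fix an ensemble $\rho$ and an even integer $b\geq2$. For families $F=(F_x)_x$ and $F'=(F'_x)_x$ of Hermitian matrices, put $\langle F,F'\rangle=\operatorname{Re}\sum_x\Tr(\rho_xF_xF'_x)$. This form is positive semidefinite. We write $\norm\cdot$ for its seminorm, and also for the induced $\ell_2$ seminorm on sequences of such families.

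Let $f$ take values in $\bits^b$, and let $p$ be any function. A \emph{cell} of the problem $(f\mid p)$ is a nonempty fibre of $(f,p)$. For a given cell, let $\sigma$ be the sum of $\rho_x$ over the cell, and let $\omega\succeq\sigma$ be the sum over the fibre of $p$ that contains it. A \emph{test} $F$ assigns a projection to each cell, and hence to each $x$. For $\lambda\geq1$ its cost is
\[
 \sum_{\text{cells}}\bigl[(\lambda-1)\Tr\sigma F+\Tr(\omega-\sigma)(I-F)\bigr]
 =\sum_{\text{cells}}\bigl[\Tr(\omega-\sigma)-\Tr(\omega-\lambda\sigma)F\bigr].
\]
Let $P(\lambda)$ be the minimum cost, and let $\ex_\lambda(F)$ be the cost of $F$ minus $P(\lambda)$. For $\lambda=2^u$ the minimum is attained by $\Pi_u=\{\omega-2^u\sigma>0\}$. Expanding the square gives
\begin{equation}\label{eq:excess}
 \ex_\lambda(F)=\sum_{\text{cells}}\Tr|\omega-\lambda\sigma|\,(F-\Pi_u)^2.
\end{equation}

The function $P$ is concave and nondecreasing, with $P(1)=0$ and $P\leq2^b|\rho|$. Put
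\[
 \alpha(u)=\norm{\Pi_u}^2=\sum_{\text{cells}}\Tr\sigma\Pi_u,\qquad \beta(u)=2^{-u}P(2^u).
\]
Then $\alpha(u)$ is a supergradient of $P$ at $2^u$, so $\alpha$ is nonincreasing and $P(\lambda)=\int_1^\lambda\alpha(\log\lambda')\,d\lambda'$. Moreover,
\begin{equation}\label{eq:entropy}
 H(f\mid p)=\int_0^\infty\alpha(u)\,du=\int_0^\infty\beta(u)\,du.
\end{equation}
The two integrals agree by Fubini's theorem. If all $\rho_x$ are invertible, then $H(f\mid p)=\sum_{\text{cells}}\Tr\sigma(\log\omega-\log\sigma)=\int\alpha$ by Theorem~\ref{thm:cake}. The general case follows because $H(f\mid p)$ and $\int\beta$ are continuous in $\rho$.

Let $\mathcal W_j=[2+4bj,\,2+4b(j+1))$ for $j\geq0$. For a measurable family of tests $F=(F_u)_{u\geq0}$, define its \emph{vector} and its \emph{regret} by
\[
 \vv(F)=\Bigl(\int_{\mathcal W_j}F_u\,du\Bigr)_{j\geq0},\qquad R(F)=\int_0^\infty2^{-u}\ex_{2^u}(F_u)\,du.
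\]
The \emph{prediction vector} is $\vv(f\mid p)=\vv(\Pi)$. It depends only on the partitions defined by $p$ and by $(f,p)$. All prediction vectors lie in the same space.

\begin{lemma}[Stability]\label{lem:stability}
Let $0<\theta\leq1/2$. Every family $F$ of tests for $(f\mid p)$ satisfies
\[
 \norm{\vv(F)-\vv(f\mid p)}^2\leq\frac{8b}\theta R(F)+32b\theta H(f\mid p).
\]
In particular, if $p$ determines $p'$, then
\begin{equation}\label{eq:stability}
 \norm{\vv(f\mid p')-\vv(f\mid p)}^2\leq\frac{8b}\theta\bigl(H(f\mid p')-H(f\mid p)\bigr)+32b\theta H(f\mid p).
\end{equation}
\end{lemma}
\begin{proof}
Fix $u\geq2$, and put $\lambda=2^u$ and $\lambda_\pm=(1\pm\theta)\lambda$. We have $2\theta\lambda\sigma\preceq|\omega-\lambda_-\sigma|+|\omega-\lambda_+\sigma|$. Using \eqref{eq:excess} at $\lambda_\pm$ and the inequality $(S+S')^2\preceq2S^2+2S'^2$, we obtain
\[
 2\theta\lambda\norm{F_u-\Pi_u}^2\leq2\sum_\pm\bigl(\ex_{\lambda_\pm}(F_u)+\ex_{\lambda_\pm}(\Pi_u)\bigr)
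 =4\ex_\lambda(F_u)+4\bigl(2P(\lambda)-P(\lambda_-)-P(\lambda_+)\bigr).
\]
The equality holds because the cost of a fixed test is affine in $\lambda$. By concavity of $P$,
\[
 \norm{F_u-\Pi_u}^2\leq\frac{2\ex_\lambda(F_u)}{\theta\lambda}+2\bigl(\alpha(\log\lambda_-)-\alpha(\log\lambda_+)\bigr).
\]
Integrate over $u\geq2$. The last difference integrates to at most $\alpha(1)\log\frac{1+\theta}{1-\theta}\leq4\theta H(f\mid p)$. Hence $\int_2^\infty\norm{F_u-\Pi_u}^2du\leq2R(F)/\theta+8\theta H(f\mid p)$. Cauchy--Schwarz on each $\mathcal W_j$ gives the first claim.

For the second claim, use the optimal tests for $(f\mid p')$ as tests for $(f\mid p)$. When a cell is split, the new matrices $\sigma$ add up to the old one, and the new matrices $\omega-\sigma$ add up to at most the old one. So the cost does not increase, and by \eqref{eq:entropy} the regret is at most $H(f\mid p')-H(f\mid p)$.
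\end{proof}

\begin{lemma}[The mean vector]\label{lem:mean}
Suppose $\rho_E\preceq2^gI$ with $g\geq0$. Let $f_1,\ldots,f_M$ take values in $\bits^b$, put $H=H(f_1,\ldots,f_M)$, and let $\bar\vv$ be the mean of the vectors $\vv(f_i\mid f_{<i})$. For $0<\theta\leq1/2$,
\[
 \sqrt M\,\norm{\bar\vv}\leq\sqrt{\frac{g+2\log M+1}{M}\,H}+O_b\Bigl(\sqrt{N(\rho)/\theta+\theta H}\Bigr).
\]
\end{lemma}
\begin{proof}
Put $\epsilon=M^{-2}$ and $g^+=g+2\log M+1$. For the problem $(f_i\mid f_{<i})$, consider the tests
\[
 F^i_u=\{(\omega+\epsilon I)-2^u(\sigma+\epsilon I)>0\}\preceq\Pi_u.
\]
On a cell, the excess cost at $\lambda=2^u$ is the sum of the eigenvalues of $\omega-\lambda\sigma$ in $(0,(\lambda-1)\epsilon]$. This is at most $\min\{\lambda\epsilon\rank\omega,\Tr\omega\}$. Each fibre of $f_{<i}$ contains at most $2^b$ cells, so $\ex_\lambda(F^i_u)\leq2^bN(\rho)\sqrt{\lambda\epsilon}$ and $R(F^i)\leq3\cdot2^bN(\rho)/M$. Lemma~\ref{lem:stability} gives
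\[
 \sum_i\norm{\vv(F^i)-\vv(f_i\mid f_{<i})}^2=O_b(N(\rho)/\theta+\theta H).
\]

It remains to show that $\norm{\sum_i\vv(F^i)}^2\leq g^+H$. Fix $x$. The matrix $\sigma$ at $x$ for problem $i$ is the matrix $\omega$ at $x$ for problem $i+1$. By Theorem~\ref{thm:cake} the sum over $i$ telescopes, and at $x$ we get
\[
 \sum_i\int_0^\infty F^i_u\,du\preceq\log(\rho_E+\epsilon I)-(\log\epsilon)I\preceq g^+I.
\]
Thus $G_j=\sum_i\int_{\mathcal W_j}F^i_u\,du$ satisfies $0\preceq G_{j,x}\preceq g^+I$. Therefore $\sum_j\norm{G_j}^2\leq g^+\sum_{j,x}\Tr\rho_xG_{j,x}\leq g^+H$, where the last step uses $F^i_u\preceq\Pi_u$ and \eqref{eq:entropy}.
\end{proof}

View a $b$-bit symbol as a pair over $\F_{2^{b/2}}$. For $\xi\in\F_{2^{b/2}}$, put $h_\xi(v_1,v_2)=v_1+\xi v_2$. Two distinct symbols collide for at most one $\xi$.

\begin{lemma}[Hashing one symbol]\label{lem:hash}
For uniform $\xi$,
\[
 \E_\xi H(f\mid h_\xi(f),p)\leq\frac1{2b}\norm{\vv(f\mid p)}^2+\frac{20}bH(f\mid p).
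\]
\end{lemma}
\begin{proof}
Put $l=b/2$ and $H=H(f\mid p)$. Choose a finite measure $\nu$ on $(0,\infty)$ with $\alpha(u)=\nu((u,\infty))$ almost everywhere. Then $\int s\,d\nu(s)=H$ and $\beta(u)=2^{-u}\int(2^{\min\{s,u\}}-1)\,d\nu(s)$. Let $\phi(s)=\sum_j|\mathcal W_j\cap[0,s]|^2$.

\emph{The entropy after hashing.} The problem $(f\mid h_\xi(f),p)$ has the same cells as $(f\mid p)$, and on average its matrix $\omega-\sigma$ is at most $2^{-l}$ times the old one. At parameter $\lambda$, use the old optimal test for parameter $1+2^l(\lambda-1)$. Its expected cost is at most $2^{-l}P(2^l\lambda)$. By \eqref{eq:entropy},
\[
 \E_\xi H(f\mid h_\xi(f),p)\leq\int_l^\infty\beta(u)\,du\leq\int\Bigl((s-l)_++\frac{2s}l\Bigr)d\nu\leq\int(s-2-l)_+\,d\nu+\frac{4H}l.
\]
In the middle step we used $(2^s-1)2^{-l}\leq s/l$ for $s\leq l$. If $0\leq s-2\leq8l$, then $\phi(s)=(s-2)^2\geq4l(s-2-l)$. If $s-2>8l$, then $\phi(s)\geq4l(s-2)$. Hence
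\begin{equation}\label{eq:hashloss}
 \E_\xi H(f\mid h_\xi(f),p)\leq\frac1{2b}\int\phi\,d\nu+\frac{8H}b.
\end{equation}

\emph{The length of the vector.} Let $2\leq u'\leq u$, and put $\lambda=2^u$, $\lambda'=2^{u'}$ and $Q=I-\Pi_{u'}$. Since $(\omega-\lambda\sigma)\Pi_u\succeq0$, each cell satisfies
\[
 (\lambda-1)\operatorname{Re}\Tr\sigma\Pi_uQ\leq\operatorname{Re}\Tr(\omega-\sigma)\Pi_uQ
 =\Tr(\omega-\sigma)Q-\operatorname{Re}\Tr(\omega-\sigma)(I-\Pi_u)Q.
\]
By Cauchy--Schwarz, the right side summed over cells is at most $P(\lambda')+\sqrt{P(\lambda)P(\lambda')}\leq2\sqrt{P(\lambda)P(\lambda')}$. Dividing by $\lambda-1\geq\lambda/2$ gives
\[
 \alpha(u)-\langle\Pi_u,\Pi_{u'}\rangle\leq2\cdot2^{-|u-u'|/2}\bigl(\beta(u)+\beta(u')\bigr).
\]
The integral of the right side over $[0,\infty)^2$ is at most $24H$. Therefore
\[
 \int\phi\,d\nu=\sum_j\iint_{\mathcal W_j^2}\alpha(\max\{u,u'\})\,du\,du'\leq\norm{\vv(f\mid p)}^2+24H.
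\]
Substituting this in \eqref{eq:hashloss} proves the lemma.
\end{proof}

\subsection{The halving map}
\begin{proof}[Proof of Theorem~\ref{thm:halving}]
\emph{Construction.} Fix an even $b\geq160/\delta$ and put $\ell=\lfloor n/(2b)\rfloor$. Write the first $2\ell b$ input bits as $W=(A,B)$, where $A$ and $B$ each consist of $\ell$ symbols of $b$ bits. For $\pi\in\Psi$, define strings $Z^\pi$ and $\widetilde Z^\pi$ of $\ell$ symbols by
\[
 Z^\pi_i=A_i+B_{\pi(i)},\qquad \widetilde Z^\pi_j=B_j+A_{\pi^{-1}(j)},
\]
where an undefined summand is zero. Let $h_\xi(W)$ be the result of applying $h_\xi$ to every symbol. Form the list of pairs
\[
 (A,B);\qquad (Z^\pi,B)\text{ and }(\widetilde Z^\pi,A)\text{ for }\pi\in\Psi;\qquad (h_\xi(W),h_{\xi+1}(W))\text{ for }\xi\in\F_{2^{b/2}}.
\]
Repeat $(A,B)$ until the length of the list is a power of two. The seed selects a pair and one of its members, which is the output.

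\emph{Correctness.} Put $H=H(W)\geq H(X)-2b|\rho|$. Each pair $(f,f')$ determines $W$, so $H(f)+H(f')=H+\MI(f:f')$. Let $\mathcal E$ be the sum of these mutual informations over the list. Then $\E_yH(C_y)=H/2+2^{-d}\mathcal E$, where $d$ is the seed length. Let $\theta>0$ be a small constant. The theorem follows if $N(\rho)\geq\theta^2H$ or $\mathcal E\geq\theta^2H$. Suppose both inequalities fail, so that $H>0$. We derive a contradiction. Implied constants may depend on $b$, but not on $\theta$.

\emph{Matched symbols have nearby vectors.} Put $\mathbf a_i=\vv(A_i\mid A_{<i})$ and $\mathbf b_j=\vv(B_j\mid A,B_{<j})$. Fix $\pi\in\Psi$. For $i\in\operatorname{dom}\pi$, write $j=\pi(i)$ and $S_i=A_i+B_j$. Consider the four vectors
\[
 \mathbf a_i,\qquad \vv(A_i\mid A_{<i},B)=\vv(S_i\mid A_{<i},B),\qquad \vv(S_i\mid A_{<i},B_{<j}),\qquad \vv(S_i\mid A,B_{<j})=\mathbf b_j.
\]
The equalities hold because the partitions agree. Inequality \eqref{eq:stability} applies to each two consecutive vectors. For the first two, the entropy differences sum over $i$ to at most $\MI(A:B)$. Since $\pi$ is increasing, $(A_{<i},B_{<j})$ determines $Z^\pi_{<i}$. Also, $(A_{<i},B)$ and $(Z^\pi_{<i},B)$ determine each other. Hence
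\[
 H(S_i\mid A_{<i},B_{<j})-H(S_i\mid A_{<i},B)\leq H(Z^\pi_i\mid Z^\pi_{<i})-H(Z^\pi_i\mid Z^\pi_{<i},B),
\]
and by the chain rule these differences sum to at most $\MI(Z^\pi:B)$. Symmetrically, the differences for the last two vectors sum to at most $\MI(\widetilde Z^\pi:A)$. In each of the three comparisons, the entropies under the finer conditioning sum to at most $H$. Therefore
\[
 \sum_{i\in\operatorname{dom}\pi}\norm{\mathbf a_i-\mathbf b_{\pi(i)}}^2=O(\mathcal E/\theta+\theta H)=O(\theta H).
\]

\emph{All vectors are short.} The last bound includes the case $\pi=\mathrm{id}$. So the right side of \eqref{eq:poincare} is $O(\theta H)$, and the $2\ell$ vectors $\mathbf a_i,\mathbf b_j$ have total squared distance $O(\theta H)$ from $\bar{\mathbf b}$. The same then holds for their own mean $\bar\vv$. Apply Lemma~\ref{lem:mean} to $A_1,\ldots,A_\ell,B_1,\ldots,B_\ell$ with $g=(1-\delta)n$. For large $n$,
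\[
 \sum_i\norm{\mathbf a_i}^2+\sum_j\norm{\mathbf b_j}^2=2\ell\norm{\bar\vv}^2+O(\theta H)\leq\bigl((1-\delta/2)b+O(\sqrt\theta)\bigr)H.
\]

\emph{Hashing gains entropy.} The chain rule and Lemma~\ref{lem:hash} now give
\[
 \E_\xi H(W\mid h_\xi(W))\leq\Bigl(\frac12-\frac\delta4+\frac{20}b+O(\sqrt\theta)\Bigr)H\leq\Bigl(\frac12-\frac\delta8+O(\sqrt\theta)\Bigr)H.
\]
On the other hand, the hash pairs in the list give $\E_\xi H(h_\xi(W))\leq H/2+\mathcal E$. So the left side is at least $(1/2-\theta^2)H$. This is a contradiction when $\theta$ is small enough.
\end{proof}

\section{Matrix Condensers with a Constant Seed}
We amplify the halving map into one condenser that loses only a small fraction of the entropy at every scale.

\begin{theorem}\label{thm:const}
Fix an integer $\gamma\geq1$ and $0<\delta<1$. There is a constant $g_0$ such that, for every integer $b\geq g_0$, some constant-seed linear map from $\gamma b$ bits to $b$ bits is a $(g,\delta g,\delta)$ matrix condenser for all $g_0\leq g\leq b$ simultaneously.
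\end{theorem}

\subsection{Low entropy rates}
\begin{lemma}\label{lem:low}
For every $0<\theta<1$ there is $0<c_\theta\leq1$ with the following property. For every fixed $\gamma$ and all sufficiently large $b$, there is a constant-seed linear map $C$ from $\gamma b$ bits to $b$ bits such that $\E_yH(X\mid C_y)\leq\theta H(X)+O_{\theta,\gamma}(N(\rho))$ whenever $\rho_E\preceq2^{c_\theta b}I$.
\end{lemma}
\begin{proof}
Take $c$ from Theorem~\ref{thm:halving} with $\delta=1/2$. A bound $\rho_E\preceq2^gI$ passes to the ensemble $(\rho_{f=z})_z$ and to the restriction of $\rho$ to a fibre of $f$. The quantity $N$ does not increase in the first case and is additive over fibres in the second. So the theorem can be applied to functions of $X$, and conditionally on earlier outputs. We omit additive terms $O(N(\rho))$ below.

A composition of $i$ independent halving maps sends $n$ bits to at most $2^{-i}n$ bits. It keeps a $(1/2+c)^i$ fraction of the entropy in expectation, provided $g\leq2^{-i-1}n$. Concatenate $2^{i-1}$ independent copies. The output has at most $n/2$ bits, and the fraction of the entropy that it misses is at most
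\[
 \bigl(1-(1/2+c)^i\bigr)^{2^{i-1}}\leq\exp\bigl(-(1+2c)^i/2\bigr).
\]
Let $i_j\geq1$ be least such that the right side is at most $\theta2^{-j}$. Then $2^{i_j}=O_\theta(j^{O(1)})$. For $j=\lceil\log\gamma\rceil,\ldots,1$, use this map with $i=i_j$ to pass from $2^jb$ bits to $2^{j-1}b$ bits. The losses add up to at most $\theta H(X)$. All steps are valid if $g\leq c_\theta b$, where $c_\theta=\inf_{j\geq1}2^{j-i_j-1}>0$.
\end{proof}

\begin{lemma}[Rounding]\label{lem:round}
Let $g\geq1$ and $0\leq\theta\leq1$. Suppose $\E_yH(X\mid C_y)\leq\theta H(X)+KN(\rho)$ for all ensembles with $\rho_E\preceq g2^gI$. Then every $g$-bounded $\rho$ satisfies
\[
 \E_y\M_\rho(C_y)\leq(\theta g+\log g+2K+5)|\rho|.
\]
\end{lemma}
\begin{proof}
Let $P_x=\{\rho_x>\lambda_x\}$ for independent uniform $\lambda_x\in[0,1]$. Then $\E P_x=\rho_x$ and $\E\Tr P_E^2\leq\Tr\rho_E^2+|\rho|\leq2^{g+1}|\rho|$. Put $Q=\{P_E\leq g2^g\}$ and $\sigma_x=QP_xQ$. It follows that $\E\Tr P_E(I-Q)\leq2|\rho|/g$. Convexity and Lemma~\ref{lem:tails}(3) give $\T_\rho(C_y,t+1)\leq\E\T_\sigma(C_y,t)+2|\rho|/g$. Since $\T_\rho(C_y,t)=0$ for $t\geq g$, we get $\M_\rho(C_y)\leq\E\M_\sigma(C_y)+3|\rho|$.

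The ensemble $\sigma$ has total trace and total rank at most $|P|$. As $\lambda\log\lambda\geq-1$, it satisfies $-|P|\leq S(X)\leq0$, and hence $H(X)\leq(g+\log g+1)|P|$. By \eqref{eq:meanloss},
\[
 \M_\sigma(C_y)\leq S(C_y)+|P|\leq H(X\mid C_y)+|P|.
\]
Apply the hypothesis to $\sigma$, and use $\E|P|=|\rho|$.
\end{proof}

\subsection{Raising the output rate}
Call a rate $\mu\in(0,1]$ \emph{attainable} if the following holds for every fixed $\gamma$ and all sufficiently large $b$. There are a constant-seed linear map $C$ from $\gamma b$ bits to $b$ bits and a number $g\in[0,2b]$ such that
\begin{equation}\label{eq:attain}
 \E_y\M_\rho(C_y)\leq(g-\mu b)|\rho|\qquad\text{for every $g$-bounded $\rho$.}
\end{equation}

\begin{lemma}\label{lem:concat}
Let $\mu$ be attainable, and fix $\gamma$ and $0<\delta<1$. For all sufficiently large $b$, some constant-seed linear map from $\gamma b$ bits to $b$ bits is a $(\mu b,\delta b,\delta)$ matrix condenser.
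\end{lemma}
\begin{proof}
Put $\beta=\delta/8$ and $\kappa=\log(2/\beta+1)$. Fix an integer $M\geq1/\beta$ with $\exp(-\beta^2M)\leq\delta$, and put $l=\lfloor b/M\rfloor$. Choose a map $C$ from $\gamma b$ bits to $l$ bits and a number $g\leq2l$ as in \eqref{eq:attain}. Let $C^j$ be the concatenation of $j$ independently seeded copies. We show by induction on $j$ that, for every real $v$ and every $v$-bounded $\rho$,
\begin{equation}\label{eq:concat}
 \E\,\T_\rho(C^j,g+j\kappa)\leq\exp\bigl(\beta v/l-j\beta(\mu-4\beta)\bigr)|\rho|.
\end{equation}
If $v\leq g$, the left side is zero. If $v>g$ and $j=0$, the right side is at least $|\rho|$.

Now let $v>g$, $j\geq1$ and $\rho\neq0$. Assign to each eigenvalue $\lambda$ of each $\rho_{C_y=z}$ the largest multiple $\xi\in[0,g]$ of $\beta l$ such that $\lambda\leq2^{v-\xi}$. Then $\xi\geq g-\log_+(2^{g-v}\lambda)-\beta l$. Choose $y$ uniformly, and choose an eigenvalue with probability $\lambda/|\rho|$. The ensemble $2^{g-v}\rho$ is $g$-bounded, so \eqref{eq:attain} and \eqref{eq:meanloss} give $\E\xi\geq\mu l-2-\beta l\geq(\mu-2\beta)l$. Since $0\leq\xi/l\leq2$,
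\[
 \E\exp(-\beta\xi/l)\leq1-\beta(\mu-2\beta)+2\beta^2\leq\exp(-\beta(\mu-4\beta)).
\]
Apply Lemma~\ref{lem:tails}(3) with the at most $2^\kappa$ spectral projections of $\rho_{C_y=z}$ on which $\xi$ is constant. On the fibre $C_y=z$, the part with label $\xi$ is $(v-\xi)$-bounded. Apply the induction hypothesis to each part and sum. This proves \eqref{eq:concat}.

Take $j=M$ and $v=(\mu-5\beta)Ml$. Then $C^M$ is a $(v,2l+M\kappa,\delta)$ matrix condenser. At entropy $\mu b$ its loss is at most $2l+M\kappa+\mu b-v\leq7\beta b+O(1)\leq\delta b$.
\end{proof}

\begin{lemma}\label{lem:boost}
Every rate $0<\mu<1$ is attainable.
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:low} and~\ref{lem:round}, with $\theta=1/2$ and $g=c_{1/2}b/2$, show that $c_{1/2}/5$ is attainable. Fix $0<\delta<1$, and take $c$ from Theorem~\ref{thm:halving} with parameter $\delta/2$. We may assume $c\leq\delta$. It suffices to show that if $\mu\leq1-\delta$ is attainable, then so is $(1+c)\mu$.

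Put $\beta=c\mu/5$ and $g=2\mu b$. Lemma~\ref{lem:concat} gives a $(g,2\beta b,\beta)$ matrix condenser $C'$ with $2b$ output bits. Let $C$ be $C'$ followed by an independent halving map. Let $\rho$ be $g$-bounded, and cap the eigenvalues of every $\rho_{C'=z}$ at $2^{2\beta b}$. This removes trace at most $\beta|\rho|$ in expectation. After division by $2^{2\beta b}$, the capped ensemble is $g$-bounded. For large $b$, Lemma~\ref{lem:round} applies to the halving map with $\theta=1/2-c$. Integrating the tail of $C$ over $[0,g]$ gives
\[
 \E\,\M_\rho(C)\leq\bigl(\beta g+2\beta b+(\tfrac12-c)g+o(b)\bigr)|\rho|\leq\bigl(g-(1+c)\mu b\bigr)|\rho|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Put $\theta=\delta^2/2$, $c'=c_\theta\delta/10$ and $b'=\lfloor\delta b/4\rfloor$. Let $C'$ be the map of Lemma~\ref{lem:low} with $b'$ output bits. For $g_0\leq g\leq c'b$, Lemma~\ref{lem:round} gives $\E\M_\rho(C')\leq\delta^2g|\rho|$ for all $g$-bounded $\rho$. The tail is nonincreasing, so $C'$ is a $(g,\delta g,\delta)$ matrix condenser.

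Lemmas~\ref{lem:concat} and~\ref{lem:boost} give a $((1-\delta/2)b,\,c'\delta b/2,\,\delta)$ matrix condenser $C''$ with $b-b'$ output bits. For $c'b\leq g\leq b$, its loss is at most $c'\delta b/2+(g-(1-\delta/2)b)_+\leq\delta g$. By Lemma~\ref{lem:tails}(2), the concatenation $(C',C'')$ has both guarantees.
\end{proof}

\section{Condensing with Small Loss}
We now condense to exactly $k$ bits. In this section and the next, put
\[
 L_0=\max\{1,\log(\min\{k,a\}/\Delta)\}.
\]

\begin{theorem}\label{thm:cond}
Let $1\leq k\leq n$ be integers, $\Delta\geq1$ and $0<\eta\leq1/2$. There is an explicit $(k,u,\eta)$ matrix condenser $C:\bits^n\times\bits^d\to\bits^k$ with
\[
 u=\Delta+O(\log a+\log(1/\eta)),\qquad d=O\bigl(\log a+L_0\log(L_0/\eta)\bigr).
\]
\end{theorem}

\subsection{One repair step}
\begin{lemma}\label{lem:repair}
Let $k$ be even, let $\zeta\geq7$ be an integer, and let $b=d_0\zeta$ and $\epsilon\geq576\cdot2^{-2\zeta}$. Let $C$ be a $(b,\zeta,\epsilon)$ matrix condenser with $b$ output bits. Let $A$ take values in $\bits^k$, let $V$ take values in the domain of $C$, and put $B=C_y(V)$ and $A'=\Gamma_B(A)$. If $\rho_E\preceq2^kI$ and $t\geq5\zeta$, then
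\[
 \E_y\T(A',t)\leq13\bigl[\T(A,t+\zeta-1)+\T((A,V),t-2b)+\epsilon\,\T(A,t-2b)\bigr].
\]
\end{lemma}
\begin{proof}
Put $\Theta=\T((A,V),t-2b)+\epsilon\T(A,t-2b)$. Split the spectrum of each $\rho_{A=z}$ into the intervals $[0,2^{t-2\zeta}]$, $(2^{t-2\zeta},2^{t+\zeta}]$ and $(2^{t+\zeta},\infty)$. Let $Q_z$ be the middle spectral projection. Let $\rho^{\rm lo},\rho^{\rm mid},\rho^{\rm hi}$ be the three compressions of $\rho$, as in Lemma~\ref{lem:tails}(3). Then $|\rho^{\rm hi}|\leq2\T(A,t+\zeta-1)$.

Apply Lemma~\ref{lem:conditional} with $p=A$ and $w=V$, to $\rho^{\rm lo}$ at threshold $t-2\zeta-b$ and to $\rho^{\rm mid}$ at threshold $t+\zeta-b$. In both cases the middle term vanishes, so
\[
 \E_y\T_{\rho^{\rm lo}}((A,B),t-\zeta-b+3)\leq2\Theta,\qquad \E_y\T_{\rho^{\rm mid}}((A,B),t+2\zeta-b+3)\leq2\Theta.
\]
The matrix $\rho_{A'=z}$ is the sum over $e\in\bits^b$ of $\rho_{A=\Gamma_e^{-1}z,\,B=e}$. Moreover, $\rho^{\rm mid}_{A=z,B=e}$ is supported on the range of $Q_z$. Put $Q'_z=\E_eQ_{\Gamma_e^{-1}z}$. The pinching inequality gives
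\begin{equation}\label{eq:repair}
 \rho_{A'=z}\preceq24\cdot2^{t-\zeta}I+24\cdot2^{t+2\zeta}Q'_z+R_z,
\end{equation}
where $R_z\succeq0$ and $\E_y\sum_z\Tr R_z\leq12\Theta+6\T(A,t+\zeta-1)$.

Let $\bar Q=\E_zQ_z$. Since $Q_z\preceq2^{2\zeta-t}\rho_{A=z}$ and $\rho_E\preceq2^kI$, we have $\bar Q\preceq2^{2\zeta-t}I$. Hence
\[
 24\cdot2^{t-\zeta}I+24\cdot2^{t+2\zeta}\bar Q\preceq48\cdot2^{t-\zeta}I\preceq2^{t-1}I.
\]
Theorem~\ref{thm:gg}, applied to each matrix entry, and Lemma~\ref{lem:tails}(1) give
\[
 \sum_z\Tr(Q'_z-\bar Q)^2\leq2^{-8\zeta}\sum_z\Tr Q_z\leq2^{1-t-6\zeta}\,\T(A,t-2b).
\]
Using $(x-\lambda)_+\leq x^2/(4\lambda)$, we conclude that
\[
 \sum_z\Tr\bigl(24\cdot2^{t+2\zeta}(Q'_z-\bar Q)-2^{t-1}I\bigr)_+\leq576\cdot2^{-2\zeta}\,\T(A,t-2b)\leq\Theta.
\]
By \eqref{eq:repair}, $\T(A',t)\leq\Theta+\sum_z\Tr R_z$, which proves the lemma.
\end{proof}

\subsection{A chain of buffers}
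\begin{proof}[Proof of Theorem~\ref{thm:cond}]
We may assume that $k$ is even, since replacing $k$ by $k-1$ increases the loss by one.

\emph{Parameter choices.} Put $b_0=33d_0$ and $\kappa=4b_0+8$. Every condenser below comes from Theorem~\ref{thm:const} with $\gamma=32\kappa$ and $\delta=2^{-2\kappa}$. Fix an integer constant $w_0\geq\max\{g_0,\kappa\}$ and a sufficiently large integer constant $q_0\geq2\kappa$. Set
\[
 J=\lceil\log a\rceil,\qquad q=\lceil4\log(J/\eta)\rceil+q_0,\qquad i_0=\kappa J+q.
\]
For $i\geq0$, define step sizes and thresholds by
\[
 w_i=w_0\,2^{\lfloor(i-i_0)_+/q\rfloor},\qquad t_i=w_0+\cdots+w_{i-1}.
\]
The step sizes are nondecreasing, and $w_{i+q}\leq2w_i$.

Put $u=\max\{\Delta,t_{i_0+q+1}\}$, which satisfies the stated bound, and put $u_0=\min\{k,a\}$. For a $k$-bounded ensemble, the first $k$ input bits have zero tail at $u_0$. If $u\geq u_0$, we output them. Otherwise let $i^*$ be the least index with $t_{i^*}\geq u_0$. Put $s_0=i^*+\kappa J$, and let $s_1\geq i_0$ be the largest index with $t_{s_1+q+1}\leq u$.

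\emph{Construction.} The stages are $s=s_0,s_0-1,\ldots,s_1$. At stage $s$ we hold a $k$-bit string $A$ and buffers $V_1,\ldots,V_J$, where $V_j$ is padded to length $\ell_{j,s}=4\kappa8^jw_s$. Let $V_0$ be empty. Initially $A$ holds the first $k$ input bits, $V_J$ holds the other $a$ bits, and the remaining buffers are zero. To pass from stage $s$ to stage $s-1$, draw one fresh seed $y$ of constant length and proceed as follows.
\begin{enumerate}
\item \textbf{Repair.} Condense $V_1$ with seed $y$ to a string $B$ of $b_0w_s$ bits. Put $A'=\Gamma_B(A)$, using Theorem~\ref{thm:gg} with $\zeta=33w_s$.
\item \textbf{Refill.} For $1\leq j<J$, condense $V_{j+1}$ with seed $y$ to a string $U_j$ of $\ell_{j,s}/4$ bits. Put $V'_j=(B,V_{j-1},U_j)$.
\item \textbf{Record.} Put $V'_J=(B,V_J)$.
\end{enumerate}
The primed strings form the next stage. The output is the string $A$ at stage $s_1$.

The new buffers fit. For $j<J$, the length of $V'_j$ is at most $(\frac18+\frac18+\frac14)\ell_{j,s}\leq\ell_{j,s-1}$. The contents of $V_J$, without padding, never exceed $a+b_0t_{s_0+1}$ bits. Since $t_{i+q}\leq3t_i$ for $i\geq q$, we have $t_{s_0+1}\leq3^Jt_{i^*-1}\leq6^J$, so these contents fit in $4\kappa8^J$ bits. Each $\Gamma_e$ is a permutation. Hence $(A',V'_j)$ determines $(A,V_{j-1},U_j)$ for $1\leq j<J$, and $(A,V_J)$ determines the input at every stage.

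\emph{The invariant.} Fix a $k$-bounded ensemble $\rho$. At stage $s$, the strings $A,V_j$ are functions of the input that depend on the seeds drawn so far. We define an ensemble $\rho^s$, depending on the same seeds, such that $\rho^s_E\preceq\rho_E$, $\rho^s_x\preceq I$ for all $x$, and
\begin{align}
 \T_{\rho^s}(A,t_{s+q+1})&=0,\label{eq:inv1}\\
 \E\,\T_{\rho^s}((A,V_j),t_i)&\leq2^{s-i-\kappa j}|\rho|\qquad(i\geq0,\ 0\leq j\leq J).\label{eq:inv2}
\end{align}
Start with $\rho^{s_0}=\rho$. All tails vanish for $i\geq i^*$, and for $i<i^*$ the right side of \eqref{eq:inv2} is at least $|\rho|$.

Assume the invariant at a stage $s>s_1$. We first keep the ensemble $\rho^s$ and prove
\begin{equation}\label{eq:step}
 \E\,\T_{\rho^s}((A',V'_j),t_i)\leq2^{s-1-i-\kappa j}|\rho|.
\end{equation}
For $j=J$ the left side is zero. The bound is trivial if $i<s-\kappa j$. So assume $j<J$ and $i\geq s-\kappa j$; in particular $i\geq1$.

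\emph{The buffers.} Let $j\geq1$. If $i>s+q$, the tail vanishes by \eqref{eq:inv1}. Otherwise put $g=t_{i-1+2\kappa}-t_{i-1}$. Then
\[
 g_0\leq g\leq4\kappa w_{i-1}\leq8\kappa w_s\leq\ell_{j,s}/4,\qquad \delta g+3\leq w_{i-1}.
\]
So the map producing $U_j$ is a $(g,\delta g,\delta)$ matrix condenser. Apply Lemma~\ref{lem:conditional} at threshold $t_{i-1}$ with $p=(A,V_{j-1})$ and $w=V_{j+1}$, and average over the earlier seeds. By Lemma~\ref{lem:tails}(2) and \eqref{eq:inv2}, each of its three terms is at most $2^{s-i+1-\kappa(j+1)}|\rho|$. Since $24\cdot2^{-\kappa}\leq1$, this proves \eqref{eq:step}.

\emph{The string $A$.} Let $j=0$, so $i\geq s$. Apply Lemma~\ref{lem:repair} with $\zeta=33w_s$, $b=b_0w_s$, $\epsilon=2^{-\kappa}$ and $t=t_i$. Its hypotheses hold because $\delta b\leq\zeta$, $\zeta\geq33\kappa$, and $t_i\geq qw_s/2\geq5\zeta$. If $i\leq s+q$, then $t_i+\zeta-1\geq t_{i+8}$. If $i>s+q$, the first term of the lemma vanishes by \eqref{eq:inv1}. In both cases $t_i-2b\geq t_{i-4b_0}$, because the steps in between are at least $w_s/2$. By \eqref{eq:inv2}, each of the three terms has expectation at most $2^{s-i-8}|\rho|$. Since $39/256\leq1/2$, this proves \eqref{eq:step}.

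\emph{Removing the large eigenvalues.} Put $Q_z=\{\rho^s_{A'=z}\leq2^{t_{s+q}}\}$ and $\rho^{s-1}_x=Q_{A'(x)}\rho^s_xQ_{A'(x)}$. Then \eqref{eq:inv1} holds at stage $s-1$. We have $\rho^{s-1}_E\preceq\rho^s_E$ because $Q_z$ commutes with $\rho^s_{A'=z}$. By Lemma~\ref{lem:tails}(3), the compression does not increase the tail of any $(A',V'_j)$. Thus \eqref{eq:step} gives \eqref{eq:inv2} at stage $s-1$.

By Lemma~\ref{lem:tails}(1), and \eqref{eq:step} with $j=0$ and $i=s+q-1$, the expected trace removed is at most $2^{1-q}|\rho|$. Inequality \eqref{eq:gentle} and Cauchy--Schwarz give $\E\sum_x\norm{\rho^s_x-\rho^{s-1}_x}_1\leq3\cdot2^{-q/2}|\rho|$.

\emph{Total error and seed length.} Let $R=s_0-s_1$ be the number of rounds. By \eqref{eq:inv1}, the output has zero tail at $u$ for $\rho^{s_1}$. Hence
\[
 \E\,\T_\rho(C,u)\leq3R\,2^{-q/2}|\rho|.
\]
To bound $R$, put $i_1=s_1+q+2$. Then $\Delta<t_{i_1}\leq(i_0+2q)w_{i_1}$. For every integer $v\geq0$ we have $t_{i_1+(v+1)q}\geq q2^vw_{i_1}$, and this is at least $u_0$ once $v\geq L_0+\log(3+\kappa J/q)$. Therefore $R=O(J+qL_0)$, with a constant independent of $q_0$. Since $L_0\leq J$, we have $R=O(qJ)$, and a large $q_0$ makes $3R2^{-q/2}\leq\eta$.

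Each round uses $O(1)$ seed bits, so $d=O(J+L_0\log(J/\eta))$. This is the stated bound because $L_0\log(J/L_0)\leq J$. The number of rounds and all string lengths are polynomial in $n$, so $C$ is explicit.
\end{proof}

\section{Extraction with Optimal Entropy Loss}\label{sec:extract}
\subsection{From matrix condensers to conditional min-entropy}
\begin{lemma}\label{lem:bridge}
Let $0<\eta\leq1/10$ and $0\leq k\leq n$, and let $C$ be a $(k,u,\eta^2)$ matrix condenser on $n$ bits. Suppose $\hmin(X\mid E)\geq k$, and put $Z=C(X,Y)$ for an independent uniform seed $Y$. Then $\rho_{ZYE}$ is within trace distance $5\eta$ of a cq state with
\[
 \hmin(Z\mid YE)\geq k-u-\log(a+2)-2\log(1/\eta)-4.
\]
\end{lemma}
\begin{proof}
Choose a density matrix $\omega$ with $\rho_x\preceq2^{-k}\omega$ for all $x$. For $\lambda>0$, put
\[
 P_x=\{\rho_x>\lambda\},\qquad Q=\{2^{-k}\omega>\eta^2\lambda\},\qquad \sigma_x=QP_xQ.
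\]
Integration over $\lambda$ gives $\int P_x\,d\lambda=\rho_x$ and $\int\Tr Q\,d\lambda=2^{-k}\eta^{-2}$. Since $\lambda P_x\preceq2^{-k}\omega$, the matrix $(I-Q)P_x(I-Q)$ has norm at most $\eta^2$. Its rank is at most $\Tr P_x$, so its trace is at most $\eta^2\Tr P_x$. By \eqref{eq:gentle}, $\sum_x\norm{P_x-\sigma_x}_1\leq2\eta|P|$.

Now work inside the range of $Q$, where $\sigma_E\preceq2^nI$. Put $R_0=\{\sigma_E\leq2^k\}$ and $R_i=\{2^{k+i-1}<\sigma_E\leq2^{k+i}\}$ for $1\leq i\leq\lceil a\rceil$. Each ensemble $2^{-i}R_i\sigma R_i$ is $k$-bounded. For given $y,z$, let $G_i\preceq R_i$ be the spectral projection of $R_i\sigma_{C_y=z}R_i$, within the range of $R_i$, for eigenvalues at most $2^{u+i+1}$. Put $G=\sum_iG_i$ and $\widetilde\sigma_{y,z}=G\sigma_{C_y=z}G$.

By the condenser guarantee and Lemma~\ref{lem:tails}(1), these compressions remove expected trace at most $2\eta^2|P|$. Thus $\E_y\sum_z\norm{\sigma_{C_y=z}-\widetilde\sigma_{y,z}}_1\leq3\eta|P|$. The pinching inequality gives
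\[
 \widetilde\sigma_{y,z}\preceq(a+2)\sum_i2^{u+i+1}R_i\preceq(a+2)2^{u+1}\bigl(Q+2^{1-k}\sigma_E\bigr).
\]
The right side does not depend on $y$ or $z$. Its integral over $\lambda$ has trace at most $(a+2)2^{u+3-k}\eta^{-2}$.

The blocks $2^{-d}\int\widetilde\sigma_{y,z}\,d\lambda$ form a subnormalized cq state within $5\eta$ of $\rho_{ZYE}$ in trace norm. Its trace is at least $1-5\eta\geq1/2$. Normalizing it gives the required state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qcond}]
Apply Theorem~\ref{thm:const} with $b=g=k$, $\gamma=\lceil1/\mu\rceil$, and $(\delta/10)^2$ in place of $\delta$. Then apply Lemma~\ref{lem:bridge} with $\eta=\delta/10$. The loss is at most $(\delta/10)^2k+O_\delta(\log n)\leq\delta k$.
\end{proof}

\subsection{Combining the extractors}
\begin{lemma}\label{lem:ext}
Let $1\leq k\leq n$ be integers, $\Delta\geq1$ and $0<\eta\leq1/2$. There is an explicit strong quantum-proof $(k,\eta)$ extractor with
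\[
 d=O\bigl(\log a+L_0\log(L_0/\eta)\bigr),\qquad m\geq k-\Delta-O(\log a+\log(1/\eta)).
\]
\end{lemma}
\begin{proof}
Put $\eta_0=\eta/11$ and $\Delta'=\max\{1,\min\{a,\Delta/K\}\}$ for a large constant $K$. Apply the condenser of Theorem~\ref{thm:cond} with parameters $\Delta'$ and $\eta_0^2$. By Lemma~\ref{lem:bridge}, its $k$-bit output is $5\eta_0$-close to having deficiency at most $a'=\Delta'+O(\log a+\log(1/\eta))$ given $YE$. If $a'>k$, output the empty string. Otherwise apply Theorem~\ref{thm:cw} with error $\eta_0$ and an independent seed. Passing to the nearby state and back costs $10\eta_0$, so the total error is at most $\eta$.

The loss is $O(a'+\log(1/\eta))$, which is within the stated bound when $K$ is large. The second seed has $O(\log a+\log(1/\eta))$ bits. Replacing $\Delta$ by $\Delta'$ increases $L_0$ by at most a constant.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:tradeoff}]
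Round $k$ down to an integer; the case $k=0$ is trivial. Apply Lemma~\ref{lem:ext} with error $\eta/2$ and seed $Y_1$ to obtain $m_1$ bits $Z_1$. Put $\ell=\lfloor k-\Delta-m_1\rfloor\leq O(\log(n/\eta))$ and $m_2=\lfloor\ell-2\log(1/\eta)-1\rfloor$. If $m_2\leq0$, output $Z_1$.

Otherwise, note that $\hmin(X\mid Z_1Y_1E)\geq\ell$. View $X$ as a polynomial of degree less than $n$ over a field of size $2^{\ell+\lceil\log n\rceil}$, and evaluate it at a random point. Distinct inputs collide with probability at most $2^{-\ell}$. Multiply the value by a random field element and keep $m_2$ bits $Z_2$. By Lemma~\ref{lem:lhl}, $Z_2$ is $\eta/2$-close to uniform given $Z_1$, $E$ and all seeds. The triangle inequality shows that $(Z_1,Z_2)$ has error at most $\eta$.

The output has at least $k-\Delta-2\log(1/\eta)-O(1)$ bits. The last step uses $O(\log(n/\eta))$ seed bits, and $L_0\leq L$. This proves Theorem~\ref{thm:tradeoff}. Taking $\Delta=1$ gives Theorem~\ref{thm:main}.
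\end{proof}

\section{Strong Matrix Samplers}
Cheng and Wu~\cite[Corollary~3.1]{CW26} show that a strong quantum-proof $(k,\varepsilon/2)$ extractor on $n$ bits with $k\leq n-\Lambda$ is a strong $D$-dimensional $(\delta,\varepsilon)$ matrix sampler with $r=n$ and $t=2^d$.

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
Put $a=\lceil\Lambda\rceil$, $k=m+\lceil\Delta+K\log(\Lambda/\varepsilon)\rceil$ and $n=k+a$, where $K$ is a large constant. Lemma~\ref{lem:ext} with error $\varepsilon/2$ gives at least $m$ output bits, of which we keep $m$. Since $L_0\leq L+1$, the seed length is $O(\log\Lambda+L\log(L/\varepsilon))$. The correspondence gives the stated values of $r$ and $t$. For the last claim, take $\Delta=\Lambda/\log\Lambda$.
\end{proof}

\appendix
\section{Proofs for Eigenvalue Tails}\label{app:tails}
\begin{proof}[Proof of Lemma~\ref{lem:tails}]
Part~(1) holds because $\lambda\leq2(\lambda-2^t)$ for $\lambda>2^{t+1}$.

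Write $\varphi(\sigma)=\Tr(\sigma-2^tI)_+$. This function is monotone, convex and unitarily invariant. For $\sigma,\sigma'\succeq0$, let $\Xi$ be the block row $(\sigma^{1/2},\sigma'^{1/2})$. Then $\Xi^*\Xi$ has the same nonzero spectrum as $\Xi\Xi^*=\sigma+\sigma'$, and $\sigma\oplus\sigma'$ is an average of two unitary conjugates of $\Xi^*\Xi$. This gives Rotfel'd's inequality $\varphi(\sigma)+\varphi(\sigma')\leq\varphi(\sigma+\sigma')$, and part~(2) follows.

For part~(3), fix $z$ and put $\sigma=\rho_{f=z}$. For a projection $Q$, the matrix $Q\sigma Q$ has the same nonzero spectrum as $\sigma^{1/2}Q\sigma^{1/2}\preceq\sigma$. This gives the first inequality. Next, $\sum_jQ^j_z\sigma Q^j_z$ is the average of the $M$ conjugates of $\sigma$ by powers of $\sum_j\exp(2\pi\mathrm i j/M)Q^j_z$. By Rotfel'd's inequality,
\[
 \sum_j\varphi(Q^j_z\sigma Q^j_z)=\varphi\Bigl(\sum_jQ^j_z\sigma Q^j_z\Bigr)\geq M\varphi(\sigma/M)=\Tr(\sigma-M2^tI)_+.\qedhere
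\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conditional}]
Every term is a sum over the fibres of $p$. So we may assume that $p$ is constant and, after grouping, that $w=X$. Put $\rho'_x=\rho_x\{\rho_x\leq2^{t+1}\}$. By Lemma~\ref{lem:tails}(1), replacing $\rho$ by $\rho'$ changes any tail by at most $2\T(X,t)$.

Split the spectrum of $\rho_E$ into $[0,2^{t+1}]$, $(2^{t+1},2^{t+g+1}]$ and $(2^{t+g+1},\infty)$, and compress $\rho'$ to the three spectral subspaces. By Lemma~\ref{lem:tails}(3), it suffices to bound the tails of $C_y$ at $t+u+1$ for the three compressions. The first tail is zero. The third is at most the trace of its ensemble, which is at most $2\T(p,t+g)$. The second ensemble is $2^{t+1}$ times a $g$-bounded ensemble and has trace at most $2\T(p,t)$. Its expected tail is therefore at most $2\eta\T(p,t)$.
\end{proof}

\end{document}
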